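\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\BB{\mathbb B}
\def\bP{\mathbf P}
\def\bE{\mathbf E}
\def\cU{\mathcal U}
\def\cG{\mathcal G}
\def\cF{\mathcal F}
\def\cD{\mathcal D}
\def\sC{\mathsf C}
\def\sT{\mathsf T}
\def\bm{\mathbf m}
\def\la{\lessapprox}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{Diffusive limits for the ``true'' self-avoiding walk with arbitrary repulsion: high dimensions, and spread-out steps in $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Amit, Parisi and Peliti predicted that the ``true'' self-avoiding walk is diffusive in three and more dimensions, however strong its self-repulsion. Horv\'ath, T\'oth and Vet\H o proved a central limit theorem for a restricted class of rate functions, when the initial local time is sampled from a stationary Gaussian field.

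We treat the walk started from \emph{zero local time}, with \emph{no restriction on the strength of the repulsion}. We prove transience, the invariance principle and convergence of all moments for the nearest neighbour walk in every dimension above an absolute constant, and for sufficiently spread-out walks in every dimension $d\ge3$. The thresholds do not depend on the interaction. In continuous time the result covers every non-zero, non-decreasing rate function. In the original discrete time model it covers every coupling constant, including $\beta=\infty$. The proof is an induction over spatial scales.
\end{abstract}

\section{Introduction and background}

The ``true'' (or myopic) self-avoiding walk, TSAW for short, prefers the sites where it has spent less time. We study it on two kinds of lattices in which each site has many neighbours: high dimensional ones and spread-out ones. The two cases run in parallel and share their notation.

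The rest of this section defines the models and recalls what is known. Section 2 states the theorem and the three propositions which make up the induction. Section 3 develops the coupling estimates available at a single scale. Section 4 shows that atypical regions do not spread. The induction is checked in Section 5, and the diffusive limit is deduced in Section 6.

\subsection{The models}

Fix a range $\varrho\ge1$ and let $\cU:=\{e\in\Z^d:0<|e|\le\varrho\}$. The sites of $y+\cU$ are the \emph{neighbours} of $y$. The walk $X(t)$ starts at the origin, and $\ell(t,y)$ is the time it has spent at $y$ before time $t$. In particular $\ell(0,\cdot)\equiv0$.

In the \emph{continuous time model} the walk jumps from $y$ to a neighbour $z$ at rate
\begin{equation}\label{ct}
w\big(\ell(t,y)-\ell(t,z)\big),\qquad w:\R\to[0,\infty)\ \text{ non-decreasing},\quad w\not\equiv0.
\end{equation}
In the \emph{discrete time model} of \cite{APP} it jumps once per unit of time, from $y$ to a neighbour $z$ with probability
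\begin{equation}\label{dt}
e^{-\beta\ell(t,z)}\Big/\sum_{z'\in y+\cU}e^{-\beta\ell(t,z')},\qquad \beta\in[0,\infty].
\end{equation}
For $\beta=\infty$ this means a uniform choice among the least visited neighbours.

The predictions originating in \cite{APP} depend only on the dimension:
\begin{itemize}
\item[--] for $d=1$, displacement of order $t^{2/3}$;
\item[--] for $d=2$, a logarithmic correction to $t^{1/2}$;
\item[--] for $d\ge3$, displacement of order $t^{1/2}$ and a Brownian limit.
\end{itemize}
For rigorous work on related models in low dimensions, see \cite{T,TW,KP,CG}. Our subject is the third prediction.

\subsection{Earlier work}

Horv\'ath, T\'oth and Vet\H o \cite{HTV} studied the nearest neighbour continuous time model in $d\ge3$, with $\ell(0,\cdot)$ sampled from a gradient Gibbs measure which is stationary as seen from the walker. Under ellipticity, convexity, growth and analyticity conditions on $w$ they obtained diffusive bounds. They proved convergence of the finite dimensional distributions when the odd part of $w$ is linear and the even part is a quartic polynomial with small leading coefficient. As they point out, their method does not apply to the empty initial profile. We know of no published limit theorem for that profile in $d\ge3$.

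High dimension and spread-out steps are the classical settings of the lace expansion for the strictly self-avoiding walk \cite{MS}. An expansion for self-interacting walks was developed in \cite{HH} and applied there to models with a drift. We use no expansion.

The closest results in method concern the once-reinforced walk with small reinforcement. Elboim and Kozma \cite{EK}, building on \cite{ES}, proved its invariance principle for $d\ge6$. Collevecchio and Tarr\`es \cite{CT} reached $d\ge4$. Three ideas used below come from \cite{EK}: an adversary who controls the walk outside a box, a product bound for disjoint boxes, and the use of capacity to force escapes. A comparison between the number of overloaded boxes and the number of escapes appears in \cite{CT}, and our Lemma \ref{load} is a version of it.

Linearizing the error at each scale and cancelling its leading term by symmetry is the strategy of \cite{BK,SZ,BZ} for isotropic random environments. A five dimensional projection was used to produce independence in \cite{BSZ}. There the projection is a random walk by assumption, which it is not here.

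\section{Formal setup and results}

\subsection{The diffusive limit}

\begin{theorem}\label{main}
There are an absolute constant $d_0$ and constants $\varrho_0(d)$ with the following property. Assume either
\[
\textup{(HD)}\quad \varrho=1,\ d\ge d_0,\qquad\text{or}\qquad
\textup{(SO)}\quad d\ge3,\ \varrho\ge\varrho_0(d).
\]
Let $X$ be the walk \eqref{ct} with any $w$, or the walk \eqref{dt} with any $\beta$, started from zero local time. Then there is $\sigma\in(0,\infty)$ such that, as $t\to\infty$:
\begin{enumerate}
\item[(1)] $\big(t^{-1/2}X(st)\big)_{s\ge0}$ converges in law, in Skorokhod space, to $\sigma W$, where $W$ is a standard $d$ dimensional Brownian motion.
\item[(2)] All moments of $t^{-1/2}X(t)$ converge. In particular $t^{-1}\bE X_i(t)X_j(t)\to\sigma^2\delta_{ij}$.
\item[(3)] $|X(t)|\to\infty$ almost surely.
\end{enumerate}
\end{theorem}

\begin{remarks}
(1) No ellipticity, smoothness or growth condition is imposed on $w$. Examples are $e^{\beta u}$ for any $\beta\ge0$, $\max(u,0)$ and $\mathbf 1_{\{u\ge0\}}$.

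(2) The theorem falls short of the full prediction. Its small parameter is $1/|\cU|$, and it does not settle the nearest neighbour walk with arbitrary repulsion for $3\le d<d_0$. We do not compute $d_0$ or $\varrho_0$. The theorem of \cite{HTV} concerns a different initial law and allows non-monotone $w$, so it is not a special case of ours.
\end{remarks}

\subsection{The chain and its shadow}

A \emph{state} is a pair $\omega=(X,\ell)$, where $X\in\Z^d$ and the profile $\ell\ge0$ is finitely supported. A site is \emph{visited} if $\ell>0$ there, and the state is \emph{empty} if $\ell\equiv0$. We use the lazy jump chain on states. In one step it does nothing with probability $1/2$, and otherwise performs one holding period and one jump. Real time is the increase of $\sum_y\ell(y)$. The law of the chain is $\bP^\omega$, and $\bP$ refers to the empty state at the origin.

In case (SO) let $D:=d$ and let $\pi$ be the identity. In case (HD) let $D:=5$, choose five disjoint groups of $\lfloor d/5\rfloor$ coordinates, and let $\pi:\Z^d\to\Z^5$ sum the coordinates within each group. We call $x:=\pi X$ the \emph{shadow}.

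Balls $B(x,r)$, cubes and distances refer to $\Z^D$. The profile \emph{over} a set is its restriction to the preimage of that set, and $\tr\omega:=\pi(\supp\ell\cup\{X\})$. A \emph{symmetry} is a lattice isometry of $\Z^d$ which induces a lattice isometry of $\Z^D$. Every lattice isometry of $\Z^D$ arises in this way.

Unless stated otherwise, \emph{constants $c,C$ depend only on $D$}. This is why $d_0$ is absolute.

\begin{lemma}\label{energy}
Let $\cD(\ell):=\sum_{|y-z|=1}(\ell(y)-\ell(z))^2$. For every bounded stopping time $U$ in real time,
\[
\bE^\omega\cD(\ell(U))\le C_\omega+C_*\,\bE^\omega\big[U+|\supp\ell(U)|\big].
\]
Here $C_*$ depends on the model, and $C_\omega=0$ for an empty state. From every state the shadow is almost surely unbounded.
\end{lemma}

\begin{proof}
Put $u_e:=\ell(X)-\ell(X+e)$ and consider $\ell(X)+\sum F(\ell(y)-\ell(z))$, where the sum is over unordered pairs of neighbours.

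In continuous time take $F(u):=\frac12\int_0^uv\,(w(v)+w(-v))\,dv$. The drift is then $1-\frac12\sum_eu_e(w(u_e)-w(-u_e))\le1$. In discrete time take $F(u):=u^2/(2|\cU|)$, and let $\bar u$ be the average of the $u_e$. In one unit of time the sum increases by $\bar u+1/2$. The mean change of $\ell(X)$ is at most $-\bar u$, because smaller local times carry larger weights. In both cases $F\ge0$ and $u^2\le C_*(1+F(u))$, which gives the inequality.

If the walk stayed in a finite set with positive probability, the left side would grow like $t^2$ for $U=t\wedge(\text{exit time})$. So infinitely many sites are visited. This settles case (SO).

Each unvisited neighbour is the target of the next jump with probability at least $1/|\cU|$. In case (HD), the conditional Borel--Cantelli lemma therefore shows that if infinitely many sites are visited over a point of $\Z^5$, the same holds over each adjacent point. Hence the shadow is unbounded.
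\end{proof}

\subsection{Levels}

Let $K:=100D$, $A:=60DK$ and $k_*:=80AK$. For large $\Lambda$ and an integer $0\le k\le k_*$ put
\[
\lambda:=(\log\Lambda)^3,\qquad q:=\Lambda^{-K-k/80},\qquad
N:=\lambda^{-8Dk}e^{\sqrt{\log\Lambda}},\qquad p:=\exp\big(-2^{-k}\log^2\Lambda\big).
\]
We take $\Lambda$ so that those of its powers used as counts are integers, and omit other roundings. We write $a\la b$ for $a\le e^{C\sqrt{\log\Lambda}}b$. An event is \emph{tiny} if its probability is at most $e^{-c\lambda}$. A union of $\Lambda^C$ tiny events is tiny.

Let $\gamma_h$ be the probability measure on $\Z^D$ proportional to $e^{-|x|^2/2h^2}$. By Poisson summation, $\gamma_h^{*j}=\gamma_{h\sqrt j}$ and $\gamma_h$ has covariance $h^2I$, up to relative errors $O(je^{-h^2})$, which we ignore. Also $\gamma_h^{*j}\le Ch^{-D}j^{-D/2}$ for all $j$. For $f\in C^2(\R^D)$ let
\[
\|f\|_h:=\max\big(h\|\nabla f\|_\infty,\ h^2\|\nabla^2f\|_\infty\big).
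\]

A \emph{level of type $(\Lambda,k)$} consists of three objects:
\begin{itemize}
\item[--] a scale $h\ge\max(\Lambda^K,\varrho)$, for which we put $R:=\lambda h$;
\item[--] a stopping time $\tau\ge1$ of the shadow, almost surely finite from every state, up to which the shadow stays within distance $R$ of its starting point;
\item[--] a Borel set $\cG$ of \emph{good} states, membership of which depends only on $X$ and the profile over $B(x,2R)$.
\end{itemize}
Both $\tau$ and $\cG$ are invariant under symmetries, and they must satisfy (L1)--(L4) below.

Iterating $\tau$ cuts a trajectory into \emph{blocks}, which include their holding times. The times at which blocks begin are \emph{ticks}. A tick is good or bad according to its state, and it lies in a set if its shadow does. Let $\nu_\omega$ be the law of the displacement of the shadow in one block from $\omega$, and let $\mu$ be this law for an empty state. By symmetry $\mu$ is centred and has scalar covariance.

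A law $Q$ on trajectories is \emph{admissible in $B\subset\Z^D$} if it has the following form. It starts from an empty state and is given by history dependent Borel kernels. Each step adds time only at the current site and moves by an element of $\cU\cup\{0\}$. Whenever $x\in B$, the kernel is that of the chain.

\begin{enumerate}
\item[(L1)] $\|\nu_\omega-\gamma_h\|_1\le q$ for $\omega\in\cG$.

\item[(L2)] $|\nu_\omega(f)-\mu(f)|\le q^2\|f\|_h$ for $\omega\in\cG$.

\item[(L3)] Let $\omega=(X,\ell)$ and $\omega'=(X,\ell')$ be good.

\emph{Case} (SO). Their first blocks can be coupled so that, with probability at least $1-q$, the endpoints agree and the final profiles agree outside the $\lambda^{-3}h$-neighbourhood of $\{\ell\ne\ell'\}$.

\emph{Case} (HD). (i) With $\bP^\omega$-probability at least $1-q$, the second block does not \emph{touch} $\supp\ell$, that is, it visits no site in or adjacent to that set. (ii) The first two blocks from $\omega$ and $\omega'$ can be coupled so that, with probability at least $1-q$, the shadows agree after the first block and the second blocks are translates of each other.

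The couplings depend measurably on $(\omega,\omega')$.

\item[(L4)] For a cube $\sC$ of side $\lceil h\rceil$, let $F_\sC$ be the event that one of the first $N$ ticks in $\sC$ is bad. Then $Q(F_\sC)\le p$ for every $Q$ admissible in the $\lambda^7h$-neighbourhood of $\sC$.
\end{enumerate}
By (L4), empty states are good.

The following three statements hold for $\Lambda\ge\Lambda_0(D)$. The second improves the precision $q$ at some cost in $N$ and $p$. The third restores $N$ and $p$ at some cost in precision.

\begin{proposition}\label{base}
If $|\cU|$ exceeds a constant depending only on $D$ and $\Lambda$, there is a level of type $(\Lambda,0)$.
\end{proposition}

\begin{proposition}\label{stepI}
A level of type $(\Lambda,k)$ with $k<k_*$ and scale $h$ yields a level of type $(\Lambda,k+1)$ and scale $\Lambda h(1+O(\lambda^2q))$.
\end{proposition}

\begin{proposition}\label{stepII}
A level of type $(\Lambda,k_*)$ and scale $h$ yields a level of type $(\Lambda^2,0)$ and scale $\Lambda^Ah$.
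\end{proposition}

\section{Runs and couplings}

Fix a level. The \emph{run} from $\omega$ is the sequence of states $\omega_j=(X_j,\ell_j)$ at the ticks $j=0,1,\dots$, with shadows $x_j$. Block $j$ leads from tick $j$ to tick $j+1$. Let $\zeta$ be the index of the first bad tick, and let $S_j$ be a random walk from $x_0$ with step law $\gamma_h$.

Call $\omega$ \emph{$m$-stable} if $\bP^\omega(\zeta\le m)\le q^5$. If $\bP^\omega(\zeta\le m)\le q^{10}$, then $\omega_i$ is $(m-i)$-stable except with probability $q^5$, by Markov's inequality.

We use Khasminskii's bound in the following form. Suppose that the terms of an adapted sum lie in $[0,b]$, and that the conditional expectation of the remaining sum is always at most $b$. Then the sum exceeds $ub$ with probability at most $Ce^{-cu}$.

\begin{lemma}\label{runs}
Let $m\le q^{-1/4}$. From any state the following hold.
\begin{enumerate}
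\item[(a)] There is a coupling with $x_j=S_j$ for all $j\le m\wedge\zeta$, except with probability $mq$.
\item[(b)] If $m\ge\lambda^2$, then $\max_{j\le m\wedge\zeta}|x_j-x_0|>uh\sqrt m$ has probability at most $Ce^{-cu}$.
\item[(c)] Outside a tiny event, each ball of radius $sh$, $s\ge1$, contains at most $\lambda s^2$ of the ticks $j\le m\wedge\zeta$.
\end{enumerate}
Moreover, \textup{(d)} $\bP(\zeta\le m)\le q^{10}$.
\end{lemma}

\begin{proof}
Part (a) is (L1) iterated.

From a good state, the displacement is bounded by $R$, has mean at most $q^2h$ by (L2), and has second moment at most $Ch^2$ by (L1). So each of its coordinates $\xi$ satisfies $\bE^\omega\exp(\pm\xi/h\sqrt m)\le1+C/m$. Doob's inequality gives (b).

By (a) and $D\ge3$, the expected remaining number of ticks in a ball of radius $sh$ is always at most $Cs^2+m^2q\le Cs^2$. Khasminskii's bound gives (c), after a union bound over dyadic radii and centres on a grid of mesh $h$.

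On the event in (c), $\zeta\le m$ implies $F_\sC$ for one of $\Lambda^C$ cubes. Thus (L4) gives (d).
\end{proof}

\begin{lemma}\label{screen}
Let $\omega,\omega'$ have the same shadow, and let $m\le q^{-1/4}$. Their runs can be coupled so that, except with probability
\[
Cmq+\bP^\omega(\zeta\le m)+\bP^{\omega'}(\zeta\le m),
\]
the shadows agree at all ticks $j\le m$, and up to tick $m$:
\begin{itemize}
\item[--] in case \textup{(SO)}, $\ell_j=\ell'_j$ outside the $R$-neighbourhood of $\Delta:=\{\ell\neq\ell'\}$;
\item[--] in case \textup{(HD)}, all blocks but the first are translates of each other.
\end{itemize}
\end{lemma}

\begin{proof}
The coupling proceeds in \emph{stages}, as long as the ticks are good. We say that an unsuccessful stage \emph{slips}.

(SO) A stage is one block. If the profiles agree on $B(x_j,2R)$, use identical blocks. Otherwise use (L3). Suppose that no stage slips. A new site of disagreement is visited during the block which creates it, and lies within $\lambda^{-3}h$ of an older site of disagreement. Trace these sites back from one, say $y$, at distance more than $R$ from $\Delta$. This yields at least $\lambda^4$ different blocks beginning in $B(y,2R)$. Lemma \ref{runs}(c) excludes this outside a tiny event.

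(HD) Translate one state so that the positions coincide. The first stage consists of two blocks, coupled by (L3)(ii). Later stages are single blocks, made of identical steps until one of the walks touches the support of its own profile at tick $1$. Such a touch is a slip. By (L3)(i) at tick $j-1$, it occurs in block $j\ge2$ with probability at most $2q$.
\end{proof}

Call $\omega$ \emph{thin} if $\tr\omega\cap B(x,sh)$ can be covered by $N^2s^2$ balls of radius $R$ whenever $1\le s\le\frac32\lambda\Lambda$. The event $|S_j-x|>\lambda h\sqrt j$ is tiny. Hence a thin state satisfies
\begin{equation}\label{hit}
P\big(\dist(S_j,\tr\omega)\le10R\big)\la(j+1)^{1-D/2},\qquad j\le2\Lambda^2.
\end{equation}

\begin{lemma}\label{mix}
(a) Let $Y$, with $|Y|\le1$, be a function of $x$ and of the profile over $B(x,9R)$ as seen from $X$. Let $\omega$ be thin and $j$-stable, with $X=0$ and $j\le2\Lambda^2$. Then
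\[
|\bE^\omega Y(\omega_j)-\bE Y(\omega_j)|\la(j+1)^{1-D/2}.
\]
(b) Let $Y$, with $|Y|\le1$, be a translation invariant function of a block and of the profile over $B(x,9R)$ at its beginning. Let $Y_j$ be its value on block $j$, and put $J:=\Lambda^{1/4}$ and $\bar Y:=\bE Y_J$. For any initial state and any $m\ge\Lambda^{1/2}$, the following event is tiny: all $\omega_j$ with $j<m$ are thin and $J$-stable, and
\[
\Big|\sum_{j<m}(Y_j-\bar Y)\Big|>m\Lambda^{-1/9}.
\]
\end{lemma}

\begin{proof}
(a) Couple with the empty state by Lemma \ref{screen}. The profiles seen from the two walkers then agree except over the $R$-neighbourhood of $\tr\omega$. Now use \eqref{hit} and Lemma \ref{runs}(a),(d).

(b) For $j\ge J$ let $\xi_j:=Y_j-\bar Y$ if $\omega_{j-J}$ is thin and $J$-stable, and $\xi_j:=0$ otherwise. By (a), its conditional mean given the history at tick $j-J$ has size $\la J^{-1/2}$. Apply Azuma's inequality in each residue class modulo $J+1$. Outside a tiny event,
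\[
\Big|\sum_j\xi_j\Big|\la mJ^{-1/2}+\sqrt{mJ}\le2m\Lambda^{-1/8}.
\]
The first $J$ terms contribute at most $2J$.
\end{proof}

\section{Control of atypical regions}

This section supplies the tools for passing (L4) to the next level. The first is a form of the product bound of \cite{EK}, for which we give an entropy proof.

\begin{lemma}\label{product}
Let $B_1,\dots,B_M$ be disjoint, and let each $F_i$ be an increasing union of events depending on finitely many steps. Suppose that $F_i$ has probability at most $\varepsilon$ under every law admissible in $B_i$. Then $Q(\bigcap_iF_i)\le\varepsilon^M$ for every $Q$ admissible in $\bigcup_iB_i$.
\end{lemma}

\begin{proof}
We may assume that $F:=\bigcap_iF_i$ depends on finitely many steps and that $Q(F)>0$. Put $\rho_t:=Q(F|\cF_{t+1})/Q(F|\cF_t)$, read as $1$ if the denominator vanishes. Let $B_0$ be the complement of $\bigcup_iB_i$. Let $Z_i$ be the product of the $\rho_t$ over the steps at whose beginning the shadow is in $B_i$. On $F$ we have $\prod_{i=0}^MZ_i=1/Q(F)$.

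Define $Q_i$ by multiplying the kernel by $\rho_t$ at all steps which begin outside $B_i$. Then $Q_i(F)=E_Q[Z_i^{-1}|F]$. This is at most $1$ for $i=0$. It is at most $\varepsilon$ for $i\ge1$, since $Q_i$ is admissible in $B_i$. Jensen's inequality gives
\[
-\log Q(F)=\sum_{i=0}^ME_Q[\log Z_i|F]\ge-M\log\varepsilon.\qedhere
\]
\end{proof}

Suppose that an \emph{old} level is given and a \emph{new} one is being built, whose ticks are among the old ticks. Primes denote new objects, but the new scale is written $H$. Let $L:=\Lambda$ in Proposition \ref{stepI} and $L:=\Lambda^A$ in Proposition \ref{stepII}, and put $n:=L^2$. In both cases $H=(1+o(1))Lh$, $q\le L^{-K}$ and $\lambda'\in\{\lambda,8\lambda\}$. Unqualified ticks and blocks are old ones.

Let $\BB_i:=B(0,\lambda'^{\,i}H)$, and fix $Q$ admissible in $\BB_7$. Tile $\Z^D$ by cubes of side $\lceil h\rceil$. Initially the cubes meeting $\BB_6$ are \emph{open} and the others are \emph{closed}. A good tick which falls in an open cube is \emph{effective}. An open cube closes when it receives its $(N/2)$-th effective tick. It also closes when it receives a bad tick, and then we say that it has \emph{failed}. Failure of $\sC$ implies $F_\sC$.

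Fix $N_1\ge1$ and $M_1\ge0$. Let $T$ be the first time at which more than $N_1n$ effective ticks have occurred in $B(0,H)$, or more than $M_1$ cubes have failed. Let $T_0$ be the first time at which more than $N_1n/2$ effective ticks have occurred in $B(0,H)$.

\begin{lemma}\label{load}
Outside a tiny event, the following hold at all times before $T$.
\begin{enumerate}
\item[(a)] If $N_1,M_1\la1$, the number of closed cubes meeting $\BB_5$ is $\la1$.
\item[(b)] If $N_1=\lambda^{-6D}N$ and $M_1=0$, no cube meeting $\BB_5$ is closed, and at most $\lambda^{11}Nn$ ticks have occurred in $\BB_5$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A potential.} Let $\alpha_*:=(\lambda'^{\,6}L)^{-2}$ and $\kappa:=N/(4\log(1/\alpha_*))\ge N/\lambda$. Define a time dependent killing probability $\alpha$ on $\Z^D$. It equals $1$ on closed cubes. On an open cube which has received $V$ ticks it equals $\min(1,\alpha_*e^{V/\kappa})$, so it reaches $1$ already at $V=N/4$.

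Let $\Gamma$ be convolution with $\gamma_h$, let $G:=\sum_{j\ge1}\Gamma^j$, and let $g:=n^{-1}\mathbf 1_{B(0,H)}$. The kernel of $G$ is at most $Ch^{-D}$. Let $u$ be the bounded solution of
\[
u=g+\Gamma((1-\alpha)u).
\]
Then $0\le u\le g+Gg\le C$. The initial solution $u^0$ satisfies
\begin{equation}\label{uzero}
u^0\ge\lambda^{-5D}\quad\text{on }2\BB_5.
\end{equation}
Indeed, let $\lambda'^{\,10}n\le j\le2\lambda'^{\,10}n$. With probability at least $c\lambda^{-5D}$, the killed walk from a point of $2\BB_5$ is alive and in $B(0,H)$ at step $j$.

When $\alpha$ increases to $\alpha^+$, the solution decreases to some $u^+$. The resolvent identity gives
\begin{equation}\label{res}
0\le u-u^+\le G\big((\alpha^+-\alpha)u^+\big).
\end{equation}
Call $h^{-D}\sum_y(\alpha^+-\alpha)(y)u^+(y)$ the \emph{cost} of this update. Let $\Sigma$ be the total cost before $T$. A failure costs at most $C$.

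\emph{The total cost.} Number the effective ticks before $T$. There are at most $L^{D+1}$ of them. Let $y_i$ be the shadow at the $i$-th one, and let $u_i,u_i^+$ be the solutions just before and just after it. Let $\chi_i$ be the indicator of the cubes open just after it, and put
\[
a_i:=\Gamma(\chi_i\alpha_i^+u_i^+)(y_i)\in[0,C].
\]
The increase of $\alpha$ is confined to the cube of $y_i$ and is at most $\chi_i\alpha_i^+/\kappa$. So this update costs at most $Ca_i/\kappa$. By \eqref{res}, $u_i^+(y_i)\ge u_i(y_i)-a_i/2$.

Let $W_i$ be the value of $\chi_iu_i^+$ at the tick which follows. Note that $\chi_i=(1-\alpha_i^+)+\chi_i\alpha_i^+$. By (L1), the conditional mean of $W_i$ is therefore at least
\[
u_i^+(y_i)-g(y_i)+a_i-Cq\ \ge\ u_i(y_i)-g(y_i)+a_i/2-Cq .
\]
If the following tick lies in a closed cube, then $W_i=0$. If it is effective, then $W_i=u_{i+1}(y_{i+1})$. Otherwise a cube fails. Hence $\sum_{i\ge i_0}(W_i-u_i(y_i))\le C(M_1+1)$ for every $i_0$. Also $\sum_ig(y_i)\le N_1$ and $qL^{D+1}\le1$.

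It follows that the conditional expectation of the remainder of $\sum_ia_i$ is always at most $C(N_1+M_1)$. By Khasminskii's bound, outside a tiny event,
\begin{equation}\label{cost}
\sum_ia_i\le C\lambda(N_1+M_1),\qquad \Sigma\le C\lambda^2(N_1+M_1)/N+CM_1.
\end{equation}

\emph{Conclusion.} On a closed cube $\sC$ meeting $\BB_5$, \eqref{uzero} gives
\[
u^0-u\ge\Gamma\big(\mathbf 1_\sC(1-\alpha_*)u^0\big)\ge c\lambda^{-5D}.
\]
The sum of $G(\cdot,y)$ over $M$ cubes is at most $\sum_j\min(1,CMj^{-D/2})\le CM^{2/D}$. Sum \eqref{res} over all updates and over $M$ such closed cubes. We get $M^{1-2/D}\le C\lambda^{5D}\Sigma$, which proves (a).

In (b) we have $\Sigma\le C\lambda^{2-6D}=o(\lambda^{-5D})$, so $M=0$. Moreover $u\ge u^0-C\Sigma\ge\lambda^{-5D}/2$ on $2\BB_5$. Every tick in $\BB_5$ is thus effective, with $a_i\ge c\alpha_*\lambda^{-5D}$. The first bound in \eqref{cost} finishes the proof.
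\end{proof}

\begin{lemma}\label{close}
Let $N_1\ge\lambda^{3D}$, and assume the following.
\begin{itemize}
\item[--] The new level satisfies \textup{(L1)}.
\item[--] Each new block contains at most $2n$ effective ticks.
\item[--] For every $Q$ admissible in $\BB_7$, with probability at least $1-p'/2$,
\begin{equation}\label{allgood}
\text{every old tick in $\BB_4$ before $T_0$ has its state in $\cG'$.}
\end{equation}
\end{itemize}
Then the new level satisfies \textup{(L4)}, provided that $N'\le\lambda^{-2D}N_1$.
\end{lemma}

\begin{proof}
By translation invariance it suffices to consider a new cube $\sC'$ containing the origin.

At a new tick in $B(0,2R')$, begin an attempt lasting $\lambda'^{\,2}$ new blocks, unless one is in progress. An attempt stays in $\BB_4$. It succeeds if one of its new ticks is not in $\cG'$, or if its last new tick lies in $\sC'$. By (L1) at the new level, the conditional probability of success is at least $c\lambda^{-D}$.

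If $T_0<\infty$, at least $N_1/4$ new ticks have occurred in $B(0,2R')$ by time $T_0$. So $cN_1\lambda^{-2}$ attempts are complete before $T_0$. By Chernoff's bound, at least $N'$ of them succeed, outside a tiny event. On \eqref{allgood}, the first $N'$ new ticks in $\sC'$ then precede $T_0$ and are good. If $T_0=\infty$, then \eqref{allgood} suffices by itself.
\end{proof}

\section{Checking the induction}

\subsection{The first level: proof of Proposition \ref{base}}

The \emph{free} chain is obtained by reading the local times of all neighbours as zero. Its path is a lazy random walk with uniform jumps in $\cU$. We use the following domination.
\begin{quote}
On the event that all jumps land on unvisited sites, the true law of a piece of trajectory dominates its free law.
\end{quote}
This is clear for \eqref{dt}. For \eqref{ct}, put $v:=\ell(X)$. By monotonicity of $w$, the density of holding for time $t$ and then jumping to a given unvisited neighbour is at least
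\[
w(v+t)\exp\Big(-|\cU|\int_0^tw(v+s)\,ds\Big),
\]
which is the free density.

Let $h^2$ be the variance of one coordinate of the free shadow after $s$ steps. By the local central limit theorem, the $\ell^1$ distance between the law of this shadow and $\gamma_h$ tends to zero as $s\to\infty$.

This convergence is uniform in $\cU$. In case (HD) the free shadow is a lazy simple random walk on $\Z^5$ with jump probability in $[1/4,1/2]$. In case (SO) the usual Fourier proof is uniform in $\varrho$, because the characteristic function $\phi$ of a jump has $\int|\phi|^2\le C\varrho^{-D}$ and, for large $\varrho$, satisfies $|\phi(\xi)|\le1-c\min(1,\varrho^2|\xi|^2)$ on $[-\pi,\pi]^D$.

Fix $s=s(D,\Lambda)$ large. Let $\tau$ be the minimum of $s$ and the exit time of $B(x,R/3)$. For the free chain an early exit is tiny. Call a state good if at most $b$ sites over $B(x,2R)$ are visited, where $b$ will be fixed shortly.

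By domination, the first two blocks from a good state can be coupled with free ones, except with probability $2s(b+2s)/|\cU|$. For large $|\cU|$ this gives (L1) and (L2).

Two free chains can be run with the same path, and with the same holding times at all sites where their initial profiles agree. This gives (L3) in case (SO), and (L3)(ii) in case (HD). For (L3)(i), note that simple random walk on $\Z^d$, after two or more jumps, is within distance $1$ of a given site with probability at most $C/d$.

It remains to check (L4). Let $O$ be the ball of radius $3R$ about the centre of $\sC$. Ticks in $\sC$ are good until more than $b$ sites over $O$ are visited.

There are $s_1$ and $c_1>0$, depending only on $D,\Lambda,s$, with the following property. From any point of $O$, with probability at least $c_1$, the free shadow moves inside $O$ to $\sC$ and rests there for $s$ steps, all within $s_1$ steps. This produces a tick in $\sC$.

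Begin such an attempt whenever the shadow is in $O$ and none is in progress. While at most $b$ sites over $O$ are visited, domination shows that an attempt succeeds with conditional probability at least $c_1-s_1(b+s_1)/|\cU|$. At least $b/s_1-1$ attempts are completed before that number is exceeded. Choose first $b$ and then $|\cU|$ large. Then (L4) follows. \qed

\subsection{Improving the precision: proof of Proposition \ref{stepI}}

Here $L=\Lambda$, $\lambda'=\lambda$, $q'=qL^{-1/80}$ and $p'=\sqrt p$. Let $\tilde h^2I$ be the covariance of $\mu$. By (L1), $\tilde h=h(1+O(\lambda^2q))$. Put $H:=L\tilde h$. A new block consists of $n$ old blocks, but it ends early at the first tick outside $B(x,R'/2)$.

\subsubsection*{The effective drift}

This paragraph is needed only when $D=3$, and so only in case (SO). For good $\omega$ let $\bm(\omega)$ be the mean of $\nu_\omega$ divided by $q^2h$. For bad $\omega$ let $\bm(\omega):=0$. By (L2), $|\bm|\le1$. With $J=L^{1/4}$, put
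\[
\Phi(z,\ell):=\bE^{(z,\ell)}\big[\bm(\omega_J);\ x_J\in B(0,h)\big].
\]
By Lemma \ref{screen}, the values of $\Phi$ at two $J$-stable states differ by at most $\varepsilon:=CJq$ if the states have the same position and the same profile on $B(0,4R)$.

Hence there is a Borel function $\bar\Phi$ of $z$ and $\ell|_{B(0,4R)}$ such that
\begin{equation}\label{Phibar}
|\Phi-\bar\Phi|\le CJq\quad\text{on $J$-stable states.}
\end{equation}
To obtain a Borel version, fix $z$ and a component $\Phi_1$. For each integer $i$, consider the restricted profiles of the stable states with $\Phi_1\ge(i+2)\varepsilon$, and those of the stable states with $\Phi_1\le i\varepsilon$. These are disjoint analytic sets. By Lusin's separation theorem \cite[Theorem 14.7]{Ke}, some Borel set contains the first and misses the second. Let $\bar\Phi_1$ be $\varepsilon$ times the largest $i$, in a sufficiently long finite range, whose Borel set contains the given restriction.

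By Lemma \ref{runs}(a) we may truncate so that $|\bar\Phi(z,\cdot)|\le\gamma_h^{*J}(B(-z,h))$, and so that $\bar\Phi=0$ for $|z|>2JR$. Averaging over the symmetries which fix the origin makes $\bar\Phi$ covariant. Neither operation spoils \eqref{Phibar}. Define
\[
\Psi(\ell):=h^{-3}\sum_z\bar\Phi(z,\ell),\qquad \ell^y:=\ell(y+\cdot).
\]
Then $|\Psi|\le C$, and $\Psi$ depends only on the profile in $B(0,4R)$. It changes sign under reflection through the origin, so $\Psi(0)=0$.

\subsubsection*{The good states}

Let $\cG'$ consist of the states $\omega$ with the following properties.
\begin{enumerate}
\item[(G1)] $\bP^\omega\big(\zeta>2n,\ \max_{j\le2n}|x_j-x|\le R'/5\big)\ge1-q^{10}$.
\item[(G2)] $\omega$ is thin.
\item[(G3)] If $D=3$, then $\big|h^{-3}\sum_y\varphi(y)\cdot\Psi(\ell^y)\big|\le L^{2-1/10}$ for every vector field $\varphi$ supported in $B(x,R')$ with $|\varphi|\le1$ and Lipschitz constant at most $1/H$.
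\end{enumerate}
This set has the required locality and invariance.

We verify \eqref{allgood} with $N_1:=\lambda^{-6D}N$ and $M_1:=0$. Let $E$ be the event that no cube ever fails and that Lemma \ref{load}(b) holds. Then $Q(E^c)\le\Lambda^Cp$. On $E$, all ticks in $\BB_5$ before $T$ are good.

\emph{Property} (G1). By Doob's inequality, $Q(E^c|\cF_t)\le q^{11}$ for all $t$, except with probability $\Lambda^Cp$. On $E$, the $2n$ ticks which follow a tick before $T_0$ all precede $T$. Together with Lemma \ref{runs}(b), this gives (G1) at every tick in $2\BB_4$ before $T_0$. We used here that the event in (G1) is decided inside $\BB_7$, where $Q$ follows the chain.

\emph{Property} (G2). Begin a stretch of $n$ blocks at each tick in $3\BB_4$ which does not belong to an earlier stretch. Outside a tiny event, each of the first $N^2$ stretches stays within $R'$ of its beginning and satisfies Lemma \ref{runs}(c), up to its first bad tick. On $E$, at most $\lambda^{11}N+1$ stretches therefore begin before $T$.

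For $x\in2\BB_4$ and $1\le s\le\frac32\lambda\Lambda$, the ball $B(x,sh+R)$ then contains at most $(\lambda^{11}N+1)\lambda(s+\lambda)^2\le N^2s^2$ ticks before $T$. The balls of radius $R$ about these ticks cover the trace in $B(x,sh)$. This is (G2).

\emph{Property} (G3). For a block which changes the profile from $\ell$ to $\hat\ell$, put
\[
Y:=h^{-3}\sum_y\big(\Psi(\hat\ell^y)-\Psi(\ell^y)\big).
\]
Only sites $y\in B(x,5R)$ contribute. So $|Y|\le C\lambda^3$, and $Y$ has the locality required in Lemma \ref{mix}(b). Reflection symmetry of $\bP$ gives $\bar Y=0$.

Begin a window of $m:=L^{1/2}$ blocks at each tick in $\frac32\BB_4$ which does not belong to an earlier window. Windows stay in $2\BB_4$, where (G1) and (G2) hold before $T_0$. The number of windows begun before $T_0$ is $\la n/m$. By Lemma \ref{mix}(b), outside a tiny event, the sum of $Y$ over each window completed before $T_0$ has size $\la mL^{-1/9}$.

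Consider the sum in (G3) at a tick in $\BB_4$ before $T_0$. It vanishes for the empty profile, and it changes only during blocks which belong to windows. During such a block it changes by $\varphi(y_0)\cdot Y$, where $y_0$ is the shadow at the beginning of the window. The error is at most $C\lambda^3mR/H\la L^{-1/2}$. Summing, and allowing for one incomplete window, we get a bound $\la L^{2-1/9}$ for all $\varphi$ at once.

This proves \eqref{allgood}, since $\Lambda^Cp\le p'/2$. Taking $Q=\bP$ shows that empty states belong to $\cG'$. Once (L1) is checked, Lemma \ref{close} gives (L4).

In the remaining verifications, bad ticks and early endings contribute $O(q^4)$ by (G1). We omit these contributions and start the walks at the origin.

\subsubsection*{Verification of (L3)}

Take two states of $\cG'$ and run the coupling of Lemma \ref{screen}. We modify it by repairing the first slip.

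Condition on the joint past at the beginning of a stage. Let $\xi,\xi'$ be the marginals of the coupling of this stage, restricted to the event that it slips. They have the same mass $|\xi|$. Let $e,e'$ be their images under the final position of the shadow.

The shadows agree when the stage succeeds. So $e-e'$ is the difference of the two \emph{unrestricted} endpoint laws. If $|f|\le1$, then $f*\gamma_h$ extends to $\R^D$ with $\|f*\gamma_h\|_h\le C$. Applying (L2) to the one or two blocks of the stage, we obtain
\[
\|(e-e')*\gamma_h\|_1\le Cq^2 .
\]
Extend each of $\xi,\xi'$ by one further block of the chain. By (L1), the new endpoint measures differ by at most $Cq^2+2q|\xi|$. Discard the old pairing on the slip event, and couple the extended measures so that their final shadows agree as often as possible. Then restart the coupling of Lemma \ref{screen}.

Each marginal is still the chain. Indeed, its law for the stage was split into two parts, and each part was continued with the true kernel.

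The probability of an unsuccessful repair, or of a second slip, within $2n$ blocks is at most $Cn^2q^2$. It remains to consider a single repaired slip.

\emph{Case} (SO). The first slip can occur only at a tick within $3R$ of $\Delta$. Suppose that it occurs before block $n-1$. Then the endpoints agree at tick $n$, and all disagreements lie within $6R\le\lambda^{-3}H$ of $\Delta$. By (G2) and \eqref{hit}, the first slip occurs in block $n-1$ with probability $\la q/L$.

\emph{Case} (HD). Suppose that the first slip occurs before block $n-2$. Then $x_n=x_n'$, and blocks $n,\dots,2n-1$ are translates of each other. A first slip in a block $j\ge n-2$ requires one of the walks to touch the support of its profile at tick $1$. For this, $x_{j-1}$ must lie within $4R$ of its initial trace. The conditional probability of the touch is then at most $q$, by (L3)(i). By \eqref{hit}, the total probability is $\la qn\cdot n^{-3/2}=q/L$. The same estimate proves the new (L3)(i).

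Thus (L3) holds with failure probability $\la q/L$.

\subsubsection*{Verification of (L1)}

The coupling just constructed gives $\|\nu'_\omega-\mu'\|_1\la q/L$. So it suffices to treat the empty state. Put $\Theta_j:=\bE\big[(\nu_{\omega_j}-\mu)(\cdot-x_j)\big]$. Replacing one block at a time shows that the law of $x_n$ is
\[
\mu^{*n}+\sum_{j<n}\Theta_j*\mu^{*(n-1-j)}.
\]
By (L1) and (L2), $\|\Theta_j*\mu\|_1\le\|\Theta_j*\gamma_h\|_1+2q^2\le Cq^2$. This takes care of all $j<n-1$.

For $\Theta:=\Theta_{n-1}$, (L2) gives $\|\Theta*\gamma_{h/L}\|_1\le CL^2q^2$. To remove the smoothing, let $|z|\le R/L$ and consider two empty states with shadows $0$ and $z$. By (L1), their shadows can be made equal after one block, except with probability $C\lambda/L$. Continue with Lemma \ref{screen}.

At tick $n-1$ the two walkers see the same profile over $B(x_{n-1},2R)$, unless $|x_{n-1}|\le6R$. The latter has probability $\la1/L$. Since $\|\nu_\omega-\mu\|_1\le2q$ on $\cG$, we get $\|\Theta-\Theta(\cdot-z)\|_1\la q/L$. Hence $\|\Theta\|_1\la q/L$.

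Finally, let $\tilde\gamma:=\gamma_{\tilde h}$. We have $\|\mu-\tilde\gamma\|_1\la q$, and therefore
\[
\big\|\mu^{*n}-\gamma_H-n(\mu-\tilde\gamma)*\tilde\gamma^{*(n-1)}\big\|_1\la n^2q^2 .
\]
The moments of $\mu-\tilde\gamma$ of order at most two vanish. Taylor's formula then gives $\|(\mu-\tilde\gamma)*\tilde\gamma^{*(n-1)}\|_1\la qL^{-3}$. Altogether $\|\nu'_\omega-\gamma_H\|_1\la q/L$, which implies (L1).

\subsubsection*{Verification of (L2)}

Let $\omega\in\cG'$ and $\|f\|_H\le1$. Put $f_j:=f*\mu^{*(n-1-j)}$. For a state $\hat\omega$ with shadow $\hat x$, let
\[
F_j(\hat\omega):=\mathbf 1_{\cG}(\hat\omega)\,(\nu_{\hat\omega}-\mu)\big(f_j(\hat x+\cdot)\big).
\]
The same replacement as above gives
\[
\nu'_\omega(f)-\mu'(f)=\sum_{j<n}(\bE^\omega-\bE)F_j(\omega_j).
\]
By (L2), $|F_j|\le Cq^2/L$. If $D\ge4$, Lemma \ref{mix}(a) shows that the sum has size $\la q^2/L$, and we are done.

Let $D=3$. The same bound now gives only $q^2$, so we need the cancellation in (G3). Let $\varphi_j$ be $H\nabla f_j$, multiplied by a cutoff with Lipschitz constant $C/R'$ which equals $1$ on $B(0,R'/2)$ and vanishes outside $B(0,R')$.

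Expand $f_j$ to first order, and apply (L2) to the remainder, cut off at distance $2R$. For $|\hat x|\le R'/5$ this gives
\[
F_j(\hat\omega)=\frac{q^2h}{H\,|B(0,h)|}\sum_{y\in B(\hat x,h)}\bm(\hat\omega)\cdot\varphi_j(y)+r_j(\hat\omega),\qquad |r_j|\la q^2L^{-2}.
\]
By Lemma \ref{mix}(a), the $r_j$ contribute $\la q^2/L$ in total.

Put $v_j^\omega(y):=\bE^\omega[\bm(\omega_j);\,x_j\in B(y,h)]$, and let $v_j$ be the same quantity for the empty state. Since $q'^{\,2}=q^2L^{-1/40}$, it suffices to prove
\begin{equation}\label{goal}
\sum_{j<n}\Big|h^{-3}\sum_y\varphi_j(y)\cdot\big(v_j^\omega(y)-v_j(y)\big)\Big|\la L^{1-a},\qquad a:=\tfrac1{30}.
\end{equation}
By Lemma \ref{mix}(a), the $j$-th term is $\la(j+1)^{-1/2}$. So we may assume $j>L^{2-2a}$. Errors $O(nq)$ for each pair $(j,y)$ are harmless, because $q\le L^{-K}$.

Let $\mathcal Y$ be the set of $y\in B(0,R')$ within $4R$ of $\supp\ell$. By (G2), $h^{-3}|\mathcal Y|\la L^2$. For the other $y\in B(0,R')$, Lemma \ref{screen} gives $v_j^\omega(y)-v_j(y)=O(nq)$.

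Let $y\in\mathcal Y$ and $i:=j-J$. The Markov property and \eqref{Phibar} give
\[
v_j^\omega(y)=\bE^\omega\bar\Phi(x_i-y,\ell_i^y)+O(nq).
\]
We first replace $\ell_i$ by $\ell$. This matters only if some tick $i'<i$ lies in $B(y,5R)$. By the bound on $\bar\Phi$ and Lemma \ref{runs}(a), the error is at most
\[
C\sum_{i'<j-J}P\big(S_{i'}\in B(y,5R)\big)(j-i')^{-3/2}+O(nq).
\]
By \eqref{hit}, its contribution to \eqref{goal} is $\la\sum_{i'<n}(i'+1)^{-1/2}J^{-1/2}\le CL^{7/8}$.

Next, the gradient bound for the Gaussian kernel gives
\[
\sum_z\gamma_h^{*i}(y+z)\bar\Phi(z,\ell^y)=h^3\gamma_h^{*i}(y)\Psi(\ell^y)+O(\lambda Ji^{-2}).
\]
This error contributes $\la JL^{2a}$ to \eqref{goal}. The same two estimates apply to $v_j$, whose main term vanishes because $\Psi(0)=0$.

The field $h^3\gamma_h^{*i}\varphi_j$ is bounded by $Ci^{-3/2}$ and has Lipschitz constant at most $Ci^{-3/2}L^a/H$. By (G3), the main terms contribute at most
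\[
CL^{a+2-1/10}\sum_{i\ge L^{2-2a}/2}i^{-3/2}\le CL^{1+2a-1/10}=CL^{1-a}.
\]
This proves \eqref{goal}, and with it Proposition \ref{stepI}. \qed

\subsection{Restoring the tolerance: proof of Proposition \ref{stepII}}

Now $L=\Lambda^A$ and $H:=Lh$. Put
\[
a:=\frac1{2D},\qquad r:=L^ah,\qquad \delta:=L^{-a/5}=q'^{\,3}.
\]
Let $t_0$ be the first tick outside $B(x,r)$. A new block ends $n$ old blocks after $t_0$, or earlier at the first tick outside $B(x,R'/2)$. It is finite by Lemma \ref{energy}. A ball of radius $r$ receives at most $CNL^{1/2}<n$ effective ticks. So a new block contains at most $2n$ of them.

Let $\omega\in\cG'$ if, with $\bP^\omega$-probability at least $1-\delta$,
\begin{equation}\label{G}
\text{the tick $t_0$ and the next $3n$ ticks are good and lie in $B(x,R'/5)$.}
\end{equation}

\subsubsection*{Verification of (L1)--(L3)}

At $t_0$ the shadow is within $2r$ of $x$. Lemma \ref{runs}(a) gives
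\[
\|\nu'_\omega-\gamma_H\|_1\le C(\delta+nq+r/H)\le C\delta .
\]
We show below that empty states belong to $\cG'$. Then (L1) and (L2) follow, because $C\lambda'\delta\le q'^{\,2}$.

For (L3), run the two walks independently until their ticks $t_0$. Couple the next $L^{4a}$ blocks so that the final shadows agree. By Lemma \ref{runs}(a), this fails with probability at most $C(\delta+L^{-a})$. Afterwards use Lemma \ref{screen}.

In case (HD) this proves (ii), since the first two new blocks end within $3n$ blocks of $t_0$ except with probability $C\delta$. Property (i) follows from its old version applied at each of these ticks, with error $C(\delta+nq)$.

In case (SO) we use this coupling when $\dist(x,\Delta)\le3r$. All disagreements then lie within $5r+(L^{4a}+1)R\le\lambda'^{\,-3}H$ of $\Delta$. When $\dist(x,\Delta)>3r$, we take identical steps until $t_0$ and then apply Lemma \ref{screen} at once.

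\subsubsection*{Verification of (L4)}

Fix $Q$ admissible in $\BB_7$. A cube $\sC$ meeting $\BB_6$ is \emph{primed} from the first time at which $Q(F_\sC|\cF_t)\ge\sqrt p$. These conditional probabilities are computed from the kernels of $Q$, so they are defined for every history. A failed cube is primed.

Let $Q'$ be any law admissible in the $\lambda^7h$-neighbourhood of $\sC$. Switching from $Q'$ to $Q$ at the priming time gives another such law. By (L4), the $Q'$-probability that $\sC$ is ever primed is therefore at most $\sqrt p$.

Let $M_1:=\lambda^{8D}$. Among any $M_1$ cubes there are $\lambda$ whose $\lambda^7h$-neighbourhoods are disjoint. By Lemma \ref{product}, more than $M_1$ cubes are ever primed with probability at most $(\Lambda^C\sqrt p)^\lambda$, which is tiny.

Take $N_1:=e^{2\sqrt{\log\Lambda}}$. Let $E$ be the event that at most $M_1$ cubes are ever primed and that Lemma \ref{load}(a) holds. On $E$ and before $T$, the number of closed or primed cubes meeting $\BB_5$ is at most some deterministic $M\la1$. By Doob's inequality, outside a tiny event, $Q(E^c|\cF_t)\le\delta/2$ for all $t$.

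Fix a tick before $T_0$, with shadow $x\in\BB_4$, at which this bound holds. We show that its state belongs to $\cG'$.

Begin a \emph{trial} at the first effective tick from now on. The trial is \emph{short} if a bad tick occurs within $J':=L^{a/2}$ blocks. In that case the next trial begins at the first effective tick after this bad tick. Otherwise the trial is \emph{long}, and no further trial begins.

Suppose that $E$ holds. As long as the ticks stay in $B(x,r)$, time $T$ is not reached. Between trials all ticks lie in closed cubes, so the shadow moves by at most $CMR$. Each trial, except possibly the first, begins at an effective tick within $R$ of a closed cube. There are thus at most $M_2:=CM\lambda^DN\la1$ trials.

Since $(M_2+1)(J'+CM)R<r/2$ and the shadow is unbounded, a long trial occurs among the first $M_2$. It begins before $t_0$.

Now condition on the beginning of any trial in $B(x,r)$ at which at most $M$ cubes meeting $\BB_5$ are closed or primed. Call these cubes dangerous. By Lemma \ref{runs}, the run from this tick has the following properties up to index $4n\wedge\zeta$, except with probability $\la J'^{\,-1/2}$:
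\begin{itemize}
\item[--] it stays in $B(x,R'/5)$, and it is outside $B(x,r)$ at index $n$;
\item[--] it avoids the dangerous cubes after index $J'$;
\item[--] it puts fewer than $N/2$ ticks in each cube.
\end{itemize}
If these hold and $J'<\zeta\le4n$, then $F_\sC$ occurs for a cube which was not primed when the trial began. This has conditional probability at most $\Lambda^C\sqrt p$. So, apart from these exceptions, a long trial has $\zeta>4n$, and \eqref{G} holds.

Summing over $M_2$ trials, \eqref{G} fails with conditional probability at most
\[
\delta/2+e^{C\sqrt{\log\Lambda}}L^{-a/4}\le\delta.
\]
The event \eqref{G} is decided inside $\BB_7$, so the state belongs to $\cG'$. This proves \eqref{allgood} outside a tiny event. In particular, empty states belong to $\cG'$. Since $N'=e^{\sqrt{2\log\Lambda}}\le\lambda^{-2D}N_1$, Lemma \ref{close} gives (L4). \qed

\section{The diffusive limit}

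Fix $\Lambda_0(D)$ large, and let $|\cU|$ be as in Proposition \ref{base}. This defines $d_0$ and $\varrho_0(d)$. The three propositions produce levels $l=0,1,\dots$, whose parameters we index by $l$. Here $L_l$ is the ratio used in passing to level $l+1$. We have
\[
h_{l+1}=L_lh_l\big(1+O(1/\Lambda_l)\big),\qquad q_l\le\max(L_l,L_{l+1})^{-K}.
\]
The parameter $\Lambda_l$ is squared every $k_*+1$ levels, so $h_l\le\Lambda_l^C$ for large $l$. Put $m_l:=(L_lL_{l+1})^3$, so that $2m_l\le q_l^{-1/4}$.

From now on we work under $\bP$, and constants may depend on the model. An event is \emph{negligible} if its probability is $O(\Lambda_l^{-B})$ for every $B$. The induction has ignored real time, and the remaining task is to recover it.

\subsection{Geometry of the trajectory}

\begin{lemma}\label{regular}
Fix $B$. Outside a negligible event:
\begin{enumerate}
\item[(a)] the first $\Lambda_l^B$ ticks of level $l$ are good;
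\item[(b)] each ball of radius $2R_l$ contains at most $\lambda_l^{C(B)}$ of them;
\item[(c)] each of the first $\Lambda_l^B$ blocks of level $l+1$ consists of between $L_l^2$ and $L_l^2+L_l$ blocks of level $l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the first block of level $l':=l+\lceil B\rceil+2$. For each level $i$ with $l\le i<l'$, exclude two kinds of events. The first are the events $F_\sC$ for the tiles of level $i$ meeting $B(0,R_{l'})$. The second are the exceptional events of Lemma \ref{runs}(b),(c), with $u=\lambda_i/10$ and $m=2L_i^2$, for the runs of level $i$ from the first $\prod_{i<j<l'}2L_j^2$ ticks of level $i+1$. The union of all these is negligible.

Follow the trajectory up to the first bad tick of any of these levels. No block of a level above $l$ ends early. The initial part of a block from Proposition \ref{stepII} lasts at most $\lambda_iL_i^{1/D}\le L_i$ old blocks. So the counts in (c) hold at each level.

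The number of ticks of level $i$ in a ball of radius $2R_i$ is at most $4\lambda_i^3$ times the number of ticks of level $i+1$ in the concentric ball of radius $2R_{i+1}$. By downward induction it is at most $\lambda_l^{C(B)}$, which is less than $N_i$ for large $l$. A first bad tick would thus produce an excluded event $F_\sC$. So there is none.
\end{proof}

\begin{lemma}\label{range}
Fix $\eta>0$. Outside a negligible event, each of the first $m_l$ blocks of level $l$ visits at most $h_l^2\Lambda_l^\eta$ sites of $\Z^d$. Moreover, every function $f$ supported on the sites visited by these blocks satisfies
\begin{equation}\label{poinc}
\sum_yf(y)^2\le\Lambda_l^\eta\,\cD(f).
\end{equation}
\end{lemma}

\begin{proof}
Let $i:=l-k$. For a large fixed $k$, the radius $R_{i+1}$ is at most an arbitrarily small power of $\Lambda_l$. Apply Lemma \ref{regular} at the levels $i,\dots,l$, with $B$ large. A block of level $l$ then contains at most $Ch_l^2$ blocks of level $i$.

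For the first claim it suffices to show that these blocks of level $i$ have diameter at most $C\lambda_lR_{i+1}$ in $\Z^d$. This is clear in case (SO).

In case (HD) we use further projections. For each coordinate of $\Z^d$ define an isometry $\iota$. It changes the sign of this coordinate if the coordinate belongs to a group, and otherwise exchanges it with one that does. Each $\pi\circ\iota$ shares four components with $\pi$. Together, $\pi$ and these maps determine a point of $\Z^d$ linearly.

The process $\iota X$ has the same law as $X$. Apply Lemma \ref{regular} and (L1) to its blocks of level $i+1$. Outside a negligible event, among any $\lambda_l$ consecutive ones within the relevant range, one changes a shared component by more than $2R_i$. A block of $X$ of level $i$ therefore overlaps at most $\lambda_l+2$ of them. This gives the diameter bound.

For the second claim, consider a ball of radius $h_{i+1}$. It meets at most $\lambda_l^C$ blocks of level $i+1$. So the shadow visits at most $C\lambda_l^CL_i^2R_i^D=o(h_{i+1}^D)$ of its points. Every site of $\Z^d$ is thus joined to an unvisited site by a nearest neighbour path of length at most $Ch_{i+1}$. The Schwarz inequality along these paths gives $\sum f^2\le Ch_{i+1}^{d+1}\cD(f)$.
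\end{proof}

\subsection{The clock}

Let $\sT_m^l$ be the real time taken by the first $m$ blocks of level $l$.

\begin{lemma}\label{clock}
There is $\theta\in(0,\infty)$ such that $\sT^l_m/(mh_l^2)\to\theta$ in probability as $l\to\infty$, uniformly in $\Lambda_l\le m\le m_l$. For such $m$, $\sT_m^l\ge cmh_l^2$ outside a negligible event.
\end{lemma}

\begin{proof}
\emph{Lower bound.} For $t_*>0$ let
\[
\vartheta_l:=\inf_{\omega\in\cG_l}\bE^\omega\min\big(1,\sT_1^l/(t_*h_l^2)\big).
\]
By comparison with the free chain, we can fix $t_*$ so that $\vartheta_0\ge1/3$. With probability at least $1-q_{l+1}$, a block from a state of $\cG_{l+1}$ contains $L_l^2$ blocks of level $l$ which begin at good ticks. Averaging the truncated durations of the first $L_l^2$ such blocks gives $\vartheta_{l+1}\ge\vartheta_l-C(D)/\Lambda_l$. So $\vartheta_l\ge1/4$ for all $l$, since $\Lambda_0$ is large. Azuma's inequality and Lemma \ref{regular}(a) give the lower bound.

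\emph{Removing large local times.} Let $\eta:=1/70$, drop the index $l$, and put $V:=mh^2\Lambda^\eta$. Stop the walk at $\sT_m$. Stop it earlier if it arrives at a site whose addition to the range would violate \eqref{poinc} or make the range larger than $V$. Call the stopping time $U$. By Lemma \ref{range}, $U=\sT_m$ outside a negligible event.

We have $U=\sum_y\ell(U,y)\le\big(V\sum_y\ell(U,y)^2\big)^{1/2}$. Combine this with \eqref{poinc} and Lemma \ref{energy}, first at $U\wedge t$ and then letting $t\to\infty$. We obtain
\[
\bE\sum_y\ell(U,y)^2\le C\Lambda^{2\eta}V=Cmh^2\Lambda^{3\eta}.
\]
Put $b:=\Lambda^{5\eta}$, and note that $(\ell-b)_+\le\ell^2/b$. Except with probability $C\Lambda^{-\eta}$, it follows that
\[
0\le\sT_m-\sum_y\min\big(\ell(\sT_m,y),b\big)\le mh^2\Lambda^{-\eta}.
\]

\emph{Averaging.} Let $Y$ be the increase of $\sum_y\min(\ell(y),b)$ during a block, divided by $h^2\Lambda^{6\eta}$ and truncated at $1$. By Lemma \ref{range} the truncation has no effect, outside a negligible event. By Lemma \ref{runs}(c),(d), the first $m$ states are thin and $\Lambda^{1/4}$-stable, except with probability $q$.

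Lemma \ref{mix}(b) now applies. With $\theta_l:=\Lambda^{6\eta}\bar Y$ it gives
\begin{equation}\label{lln}
\bP\big(|\sT_m^l/(mh_l^2)-\theta_l|>2\Lambda_l^{-\eta}\big)\le C\Lambda_l^{-\eta}.
\end{equation}
Compare \eqref{lln} at levels $l$ and $l+1$ on the first $L_{l+1}^2$ blocks of level $l+1$, using Lemma \ref{regular}(c). We find
\[
\theta_{l+1}=\theta_l\big(1+O(1/\Lambda_l)\big)+O(\Lambda_l^{-\eta}).
\]
The errors are summable, so $\theta_l$ has a finite limit $\theta$. It is positive by the lower bound.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Given a large $t$, choose $l$ with $h_{l+1}^2\le t<h_{l+2}^2$, and put $m:=t/h_l^2$. For fixed $s>0$ we eventually have $\Lambda_l\le sm\le m_l$.

(1) By Lemma \ref{runs}(a),(d), the shadows at the first $m_l$ ticks of level $l$ coincide with a $\gamma_{h_l}$-walk, with probability tending to one. Within a block the shadow moves by at most $R_l=o(\sqrt t)$. By Lemma \ref{clock} and monotonicity, $\sT^l_{\lfloor sm\rfloor}/t\to\theta s$ in probability, locally uniformly in $s$. So $t^{-1/2}\pi X(t\,\cdot)$ converges to a Brownian motion with covariance $\theta^{-1}I$. This is the claim in case (SO).

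In case (HD), $X$ is a linear function of $\pi X$ and of the processes $\pi\iota X$ from the proof of Lemma \ref{range}. These all have the same law. So $t^{-1/2}X(t\,\cdot)$ is tight, and its limit points are continuous.

Apply Lemma \ref{screen} at tick $\lfloor sm\rfloor$, comparing with an empty state. With probability tending to one, the next $m_l$ blocks, apart from the first, are translates of those of an independent copy of the walk. The two omitted blocks take time $o(t)$ in probability.

Every limit point thus has stationary independent increments, and so is a Brownian motion. By symmetry it is centred, with covariance $\sigma^2I$. Projecting by $\pi$ identifies $\sigma^2=(\theta\lfloor d/5\rfloor)^{-1}$.

(2) By Lemma \ref{clock}, $\sT^l_{Cm}\ge t$ outside a negligible event. Lemmas \ref{runs}(b) and \ref{regular}(a) then give, for every $B$,
\[
\bP\big(|\pi X(t)|>u\sqrt t\big)\le Ce^{-cu}+O(t^{-B}).
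\]
The same bound follows for $|X(t)|$, by using the maps $\iota$ in case (HD).

We also have $\bE|X(t)|^j\le C_jt^j$ for $t\ge1$. In discrete time this is trivial. In continuous time, the first holding period at a site has hazard rate at most $|\cU|w(1)$ during its first unit of time. So the size of the range is dominated by a renewal process, and $|X(t)|$ is at most $\varrho$ times that size.

These two bounds make every power of $|X(t)|/\sqrt t$ uniformly integrable. The moments therefore converge.

(3) By Lemma \ref{runs}(a),(d), the probability that some tick $j\in[L_l,m_l]$ of level $l$ lies in $B(0,2R_l)$ is at most $L_l^{-1/3}$ for large $l$. Almost surely, for all large $l$, the shadow thus stays outside $B(0,R_l)$ from tick $L_l$ to tick $m_l$ of level $l$. By Lemma \ref{regular}(c) and the Borel--Cantelli lemma, these time intervals eventually overlap for consecutive $l$. Hence $|X(t)|\to\infty$. \qed

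\end{document}
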